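\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\diam}{\textnormal{Diam}}
\newcommand{\dv}{\textnormal{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Perelman's scalar curvature and diameter estimates for the K\"ahler-Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this note, we prove Type I bounds for the scalar curvature and for the diameter of the fibres at every singular time of the Song-Tian K\"ahler-Ricci flow with surgeries, both before and after the surgery. In particular, the Type I conjecture of Jian, Song and Tian holds on $\mathbb{Q}$-factorial projective varieties with log terminal singularities. We bound a normalized Ricci potential along conjugate heat kernels, and then count disjoint balls.
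\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a $\mathbb{Q}$-factorial projective variety of dimension $n\geq 2$ with log terminal singularities, and let $H$ be an ample $\mathbb{Q}$-divisor. Song and Tian \cite{ST} solved the unnormalized K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial \omega}{\partial t}=-\ric(\omega),\qquad \omega(0)=\omega_0\in c_1(H),
\end{equation}
for every positive current $\omega_0$ with bounded local potentials and $L^p$ volume density, $p>1$. The solution is smooth on the regular locus $X^\circ$ for $0<t<T$, where $T=\sup\{t : H+tK_X \text{ is nef}\}$. We assume $T<\infty$. Then $T$ is rational, and the semi-ample divisor $L=H+TK_X$ defines a morphism $\Phi:X\to Y$ with connected fibres onto a normal variety.

For $y\in Y$, we put
$$
\diam_t(\Phi,y)=\inf_{V\ni y}\diam\big(\Phi^{-1}(V)\cap X^\circ, g(t)\big),
$$
where $V$ runs over the open neighborhoods of $y$ and distances are measured in $(X^\circ,g(t))$. For smooth $X$ this is the diameter of the fibre. Our first result is the following.

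\begin{theorem}\label{main1}
There exist $C,\ep_0>0$ such that for $t\in(T-\ep_0,T)$,
\begin{enumerate}
\item $|R(\cdot,t)|\leq C(T-t)^{-1}$ on $X^\circ$,
\item $\diam_t(\Phi,y)\leq C(T-t)^{1/2}$ for all $y\in Y$.
\end{enumerate}
\end{theorem}

If $\Phi$ is birational and contracts one extremal ray, the flow continues for $t>T$ on a variety $X^+$ of the same kind, with a morphism $\Phi^+:X^+\to Y$ \cite{ST}. Here $X^+=Y$ for a divisorial contraction, and $X^+$ is the flip for a small contraction. The flow leaves the surgery at the same rates.

\begin{theorem}\label{main2}
In this situation, there exist $C,\ep_0>0$ such that for $t\in(T,T+\ep_0)$,
\begin{enumerate}
\item $|R(\cdot,t)|\leq C(t-T)^{-1}$ on $(X^+)^\circ$,
\item $\diam_t(\Phi^+,y)\leq C(t-T)^{1/2}$ for all $y\in Y$.
\end{enumerate}
\end{theorem}

Both theorems can be applied at each step of the analytic minimal model program.

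\begin{corollary}\label{cor}
Suppose the flow with surgeries starts from a smooth K\"ahler metric in a rational class on a projective manifold, and reaches the singular times $T_1<\dots<T_N$. Then there exists $C>0$ such that
$$
|R(\cdot,t)|\leq \frac{C}{\min_i|t-T_i|},\qquad t\in[0,T_N)\setminus\{T_1,\dots,T_N\},
$$
and the diameter bounds above hold at every $T_i$.
\end{corollary}

When $X$ is smooth and $Y$ is a point, Theorem \ref{main1} is due to Perelman (cf. \cite{SeT}). For smooth $X$ and general $Y$, it was conjectured by Jian, Song and Tian \cite[Conjecture 1.1]{JST2}, and proved by Jian and Song \cite{JS1,JS2} on all compact K\"ahler manifolds. This covers the first singular time, approached from below. To our knowledge, both estimates were open at the later singular times, and after a general surgery.

The smooth theory does not pass to $X$ by approximation. On a resolution, the Ricci current is negative along each divisor of positive discrepancy, so the usual smoothings are not super Ricci flows. For instance, the scalar curvature bound of \cite{ST} for $t<T$ assumes a crepant resolution. We refer to \cite{Sz,CC,GSS} for the corresponding elliptic problem, and to \cite{CHL} for tangent flows in the analytic minimal model program.

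Our diameter bound uses the counting argument from the approach to Perelman's estimates in \cite{JST1}. There the Ricci potential is normalized at each time and is bounded before any distance is controlled. Information is carried along conjugate heat kernels, and the bound comes from counting disjoint non-collapsed balls. Our argument has the following steps.

\begin{enumerate}
\item We show that the singular set is removable in the Bochner formula and in Perelman's entropy formula \cite{Per}, and that the resulting inequalities persist across a surgery (Sections \ref{prelim}--\ref{entropy}).
\smallskip
\item We normalize the Ricci potential $u$ by measuring $d^cu$ modulo exact forms against a conjugate heat kernel. The use of such a quotient norm to bound the scalar curvature, and its iteration over scales, are due to Jian and Song \cite{JS1}. Their iteration rests on Bamler's compactness theory \cite{BamS}, which is not available here. We replace it by an explicit inequality (Proposition \ref{hodge}).
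\smallskip
\item We construct a peak section at each point. It gives a Ricci potential with a sublevel set that contains the whole fibre, and the counting argument of \cite{JST1} then bounds the diameter.
\end{enumerate}

We do not address the termination of the program, the flow after a collapse, or pairs with non-zero boundary.

\section{Preliminary results on the weak flow}\label{prelim}

\subsection{The setting}

We prove the two theorems together. Write $X^-=X$, and fix a rational $T^-\in(0,T)$ and $a_0\in(T^-,T)$.

For Theorem \ref{main1}, put $\cI=[a_0,T)$ and $M=X^\circ$. For Theorem \ref{main2}, fix a rational $T^+>T$ before the next singular time and $b_0\in(T,T^+)$, and put $\cI=[a_0,b_0]$. In this case let $Z\subset Y$ be the union of $Y_{\rm sing}$ and the images of the exceptional loci. We regard $M=Y\setminus Z$ as an open subset of both $X^\pm$.

A compact subinterval $I$ of $(T^-,T)$ or of $(T,T^+)$ is called \emph{regular}. On such an interval we drop the signs, so that $X$ is the variety on which the flow lives. Constants $C,c$ are uniform on $\cI$, while $C_I$ may depend on $I$.

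We write $dd^c=\sqrt{-1}\partial\dbar$, omit factors of $2\pi$ in Chern classes, and take $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\ric$, $\Delta=\tr_\omega dd^c$ and $R=\tr_\omega\ric(\omega)$. We put $\Box=\partial_t-\Delta$ and $\tau=T-t$. Norms of $(1,1)$-forms in exact identities are Hermitian norms.

Embed $Y\subset\mathbb{CP}^N$ so that $\ell L=\Phi^*\mathcal{O}(1)$, and let $\theta=\ell^{-1}\omega_{FS}$, pulled back to $X^\pm$. Let $\omega_{X^\pm}$ be multiples of Fubini-Study forms in the classes of the flow at $T^\pm$. Let $\theta_t$ interpolate affinely between $\omega_{X^\pm}$ at $T^\pm$ and $\theta$ at $T$. There are adapted volume forms $\Omega^\pm$ with $dd^c\log\Omega^\pm=\partial_t\theta_t$, and (\ref{krf}) becomes
$$
\omega=\theta_t+dd^c\varphi,\qquad \dot\varphi=\log(\omega^n/\Omega).
$$

For a proper subvariety $D\supset X_{\rm sing}$, let $\rho_D=-\log\sum|s_i|^2\geq1$. Here the $s_i$ generate the ideal of $D$ twisted by a line bundle of curvature $m\omega_X$, so that $dd^c\rho_D\leq m\omega_X$. We write $\rho=\rho_{X_{\rm sing}}$, and define $\rho_Z$ on $Y$ in the same way.

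We use the following results of \cite[Sections 3--5]{ST}; see also \cite{BG}.

\begin{enumerate}
\item[(F1)] On a regular interval, $\varphi$ is smooth on $X^\circ\times I$, and
$$|\varphi|+|\dot\varphi|\leq C_I,\qquad \omega\geq e^{-C_I\rho}\omega_X.$$
The last bound is the second order estimate on a resolution, combined with the bound for the volume form.
\item[(F2)] In Theorem \ref{main2}, $\varphi$ is bounded near $t=T$ and continuous across $T$ on $M$. The metrics $\omega(t)$ are smooth on $M$ across $T$, and $\dot\varphi\leq C/(t-T)$ for $t>T$.
\end{enumerate}
Discrepancies do not decrease under the surgery \cite[Lemma 3.38]{KM}, so $\Omega^+\leq C\Omega^-$.

The Ricci potential is $u=\varphi+\tau\dot\varphi$, which is smooth on $M\times\cI$. With $\vartheta=\tr_\omega\theta$, we have
\begin{equation}\label{basic}
\begin{gathered}
\beta:=\omega-\tau\ric(\omega)=\theta+dd^cu,\qquad \partial_tu=-\tau R,\\
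\Box u=\vartheta-n,\qquad \Box(\tau^2R)=|\beta|^2-n .
\end{gathered}
\end{equation}

\subsection{The maximum principle and the heat kernel}

\begin{lemma}\label{mp}
If $v$ is bounded from above and $\Box v\leq0$ on $M\times[a,b]$, then $v\leq\sup v(\cdot,a)$. On a regular interval, $M$ may be replaced by any non-empty Zariski open subset of $X^\circ$, and the analogous statements hold for $-\partial_t-\Delta$ and for $1-\Delta$.
\end{lemma}

\begin{proof}
It suffices to find a positive supersolution which tends to infinity at the boundary, and to subtract a small multiple of it from $v$. On a regular interval, $\Delta(\rho_D+A\varphi)\leq An$ for large $A$, and $\dot\varphi$ is bounded. So we add a suitable affine function of $t$ to $\rho_D+A\varphi$.

In particular, $\Box u\geq-n$ gives $u\geq-C$ before $T$, and (F2) gives the same after $T$. On a general interval we can therefore use $\rho_Z+Au+Ant+C$.
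\end{proof}

Let $K(x,t;y,s)$ be the limit of the Dirichlet heat kernels for an exhaustion of $M$, and put
$$d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s,\qquad P_{s,t}h(x)=\int h\,d\nu_{x,t;s}.$$
By Lemma \ref{mp}, these are probability measures, and on regular intervals $K$ is the restriction of the heat kernel of $X^\circ$. The formula
\begin{equation}\label{rep}
v(t)=P_{s,t}v(s)+\int_s^tP_{t',t}(\Box v)\,dt'
\end{equation}
holds with $\geq$ if $v\geq0$ and $\Box v\geq0$, by the minimality of $K$. By Lemma \ref{mp}, it holds with equality if $v$ is bounded and $\Box v$ is bounded on one side.

\begin{lemma}\label{lower}
On $M\times\cI$ we have $R\geq-\Lambda$ for a constant $\Lambda$, and $|u|\leq C$.
\end{lemma}

\begin{proof}
We use a scaling argument, as in \cite{GLZ}. In local coordinates, $\Psi=\varphi+(t-T)\log\Omega^\pm$ satisfies $\dot\Psi=\log\det(\theta+dd^c\Psi)$. Fix $a\in(T^-,T)$. The function
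$$\Psi^c(t)=c\,\Psi\big(a+(t-a)/c\big)+n(t-a)\log c$$
solves the same equation with $c\theta$ in place of $\theta$. Hence $v=\frac12(\Psi^{1+\delta}+\Psi^{1-\delta})-\Psi$ is globally defined and vanishes at $t=a$, and $\Box v\leq0$ by the concavity of $\log\det$.

Since $\Omega^+\leq C\Omega^-$, the function $\Psi$ is within a bounded distance of $\min_\pm(t-T)\log\Omega^\pm$, which is concave in $t$. Thus $v$ is bounded from above, and so $v\leq0$. Letting $\delta\to0$ gives $R=-\ddot\Psi\geq-n/(t-a)$. The upper bound of $u$ now follows by integrating $\partial_tu=-\tau R$ from $a_0$, and backward from $b_0$.
\end{proof}

It follows that $\int K(x,t;y,s)\,dg_t(x)\leq C$. By the interior estimate in $(x,t)$, the function $K(x,t;\cdot,\cdot)$ is then bounded on $M\times[a_0,t-\ep]$ for each $\ep>0$, locally uniformly in $x$.

\subsection{Cut-off functions}

Fix a smooth $\zeta:\mathbb{R}\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. Put $\eta_k=\zeta(\rho/k)$. The next lemma uses that $X_{\rm sing}$ has codimension at least two.

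\begin{lemma}\label{cut}
Let $I$ be regular.
\begin{enumerate}
\item $k\int(|\nabla\eta_k|^2+|\Delta\eta_k|)\,dg_t$ is bounded by $C_I$, and tends to $0$ for each $t\in I$.
\item If $v\geq0$ and $e^v$ is integrable on $X^\circ$ at a fixed time, or on $X^\circ\times I$, then the corresponding integral of $v|\Delta\eta_k|$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a log resolution of the ideal of $X_{\rm sing}$, the form $m\omega_X-dd^c\rho$ is smooth and semi-positive. Its class is $m[\omega_X]-E$ with $E$ exceptional. Since $\omega$ has bounded potentials and $E\cdot[\omega]^{n-1}=0$, we get $\int_{X^\circ}|\Delta\rho|\leq C_I$ and $\int_{X^\circ}\Delta\rho=0$. Hence
\begin{equation}\label{flux}
\int_{\{\rho=c\}}|\nabla\rho|=\int_{\{\rho<c\}}\Delta\rho
\end{equation}
is bounded and tends to $0$ as $c\to\infty$. Now (1) follows from the co-area formula.

By (F1), $|\Delta\eta_k|\leq e^{Ak}$ for some $A=A_I$. The contribution of $\{v\leq2Ak\}$ in (2) tends to $0$ by (1). On the complement, $v|\Delta\eta_k|\leq ve^{v/2}\leq2e^v$, and $\Delta\eta_k$ is supported in $\{\rho\geq k\}$. This proves (2).
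\end{proof}

\begin{lemma}\label{mp2}
Let $[a,b]$ be regular, with $R\geq-\Lambda$ on it. Suppose that $\Box v\leq0$ on $X^\circ\times[a,b]$, that $v(\cdot,a)\leq0$, and that for every $t$,
\begin{equation}\label{cond}
\lim_{k\to\infty}\int_a^te^{-\Lambda s}\int v_+\Delta\eta_k\,dg_s\,ds=0 .
\end{equation}
Then $v\leq0$. Condition (\ref{cond}) holds if $e^{\ep v}\in L^1(X^\circ\times[a,b])$ for some $\ep>0$.
\end{lemma}

\begin{proof}
Integrate $\frac{d}{dt}\int\eta_kv_+\leq\int v_+\Delta\eta_k+\Lambda\int\eta_kv_+$, and use Lemma \ref{cut}.
\end{proof}

\section{The Ricci potential}\label{ricpot}

For a real function $v$ and $\lambda>0$, we write
$$Q=|\nabla v|^2,\quad p=|v_{ij}|,\quad q=|v_{i\bar j}|,\quad h_\lambda=\lambda\log(1+Q/\lambda),\quad \mu=\frac{\lambda}{\lambda+Q}.$$
Since $|\nabla Q|^2\leq Q(p+q)^2$ and $\mu^2Q/\lambda=\mu(1-\mu)$, we have
\begin{equation}\label{kato}
\begin{split}
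\mu(p^2+q^2)-\frac{\mu^2}{\lambda}|\nabla Q|^2&\geq\mu^2p^2-2\mu(1-\mu)pq\\
&\geq\max\Big\{-(1-\mu)^2q^2,\ \tfrac12\mu^2p^2-2q^2\Big\}.
\end{split}
\end{equation}
This inequality lets us work with $h_\lambda$, to which Lemma \ref{cut} applies as soon as $Q\in L^1$.

\subsection{Gradient and Laplacian estimates}

\begin{proposition}\label{pot}
\begin{enumerate}
\item On a regular interval, $\omega\geq C_I^{-1}\omega_X$, $|R|\leq C_I$, and $\ric,\nabla R\in L^2(X^\circ\times I)$.
\item On $M\times\cI$, we have $\vartheta+|\nabla u|\leq C$ and $\Box\vartheta\leq C-c|\nabla\vartheta|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1--3 we work on a regular interval $[a,b]$, and constants may depend on it. The bounds degenerate at $t=a$, which is harmless because the interval can be enlarged at each step.

\emph{Step 1.} The parabolic Schwarz lemma gives
\begin{equation}\label{schwarz}
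\Box\vartheta\leq C\vartheta^2-|\nabla\vartheta|^2/\vartheta,\qquad \Box\log(1+\vartheta)\leq C\vartheta,
\end{equation}
and likewise for $\vartheta_X=\tr_\omega\omega_X$, which is integrable. For large $A$, the function $v=(t-a)\log(1+\vartheta_X)-A\varphi$ satisfies $\Box v\leq C$. By Lemma \ref{mp2}, $v\leq C$. So $\vartheta_X$ and $\vartheta$ are bounded, and $\Box\vartheta\leq C-c|\nabla\vartheta|^2$.

\emph{Step 2.} We use the notation above for the function $u$. Since $u$ is bounded and $\Delta u=n-\tau R-\vartheta$ is bounded on one side, Caccioppoli's inequality with $\eta_k$ gives $\int Q\,dg_t\leq C$. From $\Box Q=-p^2-q^2+2\langle\nabla u,\nabla\vartheta\rangle$ and (\ref{kato}), we get
$$\Box(h_\lambda+\vartheta)\leq(1-\mu)^2q^2+CQ+C .$$
By (\ref{basic}), the function $2\tau^2R+C(1+t)$ is non-negative and its image under $\Box$ dominates $q^2$. Therefore
$$G_\lambda=\int_a^tP_{s,t}\big((1-\mu)^2q^2\big)\,ds$$
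is finite and smooth, and it decreases to $0$ as $\lambda\to\infty$. Since $\Box u^2\leq-2Q+C$, the function
$$v=(t-a)(h_\lambda+\vartheta)+Au^2-(b-a)G_\lambda$$
satisfies $\Box v\leq C$, with $A$ and $C$ independent of $\lambda$. Lemma \ref{mp2} gives $v\leq C$. Letting $\lambda\to\infty$, we obtain $(t-a)Q\leq C$.

\emph{Step 3.} Now $\Box(Q+\vartheta)\leq C-q^2$. Integrating against $\eta_k$ shows that $q$, and hence $\ric$, lies in $L^2(X^\circ\times[a,b])$. Since $|\tau R|+|\beta|\leq C(1+q)$, for suitable $A\ll A'$ the function
$$v=(t-a)\tau^2R+A(Q+\vartheta)-A'(1+t-a)$$
is a subsolution with $v(\cdot,a)\leq0$. It is bounded from below, so $v_+-(t-a)\tau^2R$ is bounded. By (\ref{basic}),
$$\tau\int R\,\Delta\eta_k\,\omega^n=-\frac{d}{dt}\int u\,\Delta\eta_k\,\omega^n-n(n-1)\int u\,dd^c\eta_k\wedge\ric\wedge\omega^{n-2}.$$
By Stokes' theorem, the last term is at most $C\|\nabla\eta_k\|_2\|\ric\|_2$ in absolute value. Also $\int u\,\Delta\eta_k\,\omega^n\to0$ uniformly. An integration by parts in time now verifies (\ref{cond}). Hence $v\leq0$, and $R$ is bounded. Integrating $\Box R^2=2R|\ric(\omega)|^2-2|\nabla R|^2$ against $\eta_k$ gives $\nabla R\in L^2$.

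\emph{Step 4.} Consider first $v=\log(1+\vartheta)-Au$, and then $v=\sqrt{1+Q}+\vartheta$. By (\ref{schwarz}), in each case $\Box v\leq C$ with a constant uniform on $\cI$. Both functions are bounded on regular intervals, so Lemma \ref{mp} bounds them uniformly up to time $T$.

For $T<s<t$, we have $v(x,t)\leq\int v\,d\nu_{x,t;s}+C$. As $s\to T$, the functions $v(\cdot,s)$ are bounded in $L^2(dg_s)$: the first because $\int\vartheta\,\omega^n$ is cohomological, the second by Caccioppoli's inequality. The kernel stays bounded, and no mass of $\nu_{x,t;s}$ is lost in the limit. So the integral converges to $\int v\,d\nu_{x,t;T}\leq C$.
\end{proof}

\subsection{Second order estimates for the linear equations}

Let $W^{1,2}$ be the space of functions or tensors on $X^\circ$ which are square integrable together with their first derivatives. In this subsection, norms are taken with respect to $dg_t$.

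\begin{lemma}\label{hardy}
If $v\in W^{1,2}$, then $\int|\nabla\eta_k|^2v^2$ is bounded by $C_I\|v\|^2_{W^{1,2}}$ and tends to $0$. In Theorem \ref{main2}, the same holds on $M$ at every $t\in\cI$ for the cut-off functions $\zeta(\rho_Z/k)$. In particular, $C_c^\infty(M)$ is dense in $W^{1,2}$.
\end{lemma}

\begin{proof}
By Proposition \ref{pot}, $\Delta\rho\leq C_I$ and $\Delta\rho_Z\leq C$, and we use nothing else. By (\ref{flux}), $\int|\nabla\eta_k|^2\to0$. Hence compactly supported functions are dense, by truncating and cutting off. For such functions, integration by parts gives Hardy's inequality
$$\int v^2\rho^{-2}|\nabla\rho|^2\leq4\int|\nabla v|^2+C_I\int v^2 .$$
It extends to $W^{1,2}$, and $|\nabla\eta_k|\leq C\rho^{-1}|\nabla\rho|\,1_{\{\rho\geq k\}}$.
\end{proof}

\begin{lemma}\label{reg}
Let $I=[a,b]$ be regular, and let $v$ be smooth and bounded on $X^\circ$, or on $X^\circ\times I$.
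\begin{enumerate}
\item If $\Delta v$ is bounded at a time $t\in I$, then $\|\nabla v\|_{W^{1,2}}\leq C_I(\|\Delta v\|_2+\|v\|_2)$.
\item If $\Box v$ is bounded and $v(\cdot,a)$ is constant outside a compact set, then $\nabla v\in L^\infty(I;L^2)\cap L^2(I;W^{1,2})$. The same holds for $\partial_t+\Delta$ with data at $t=b$.
\item If $\nabla v\in W^{1,2}$, then $\|\nabla v\|_4^2\leq C\|v\|_\infty\|\nabla^2v\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that, whenever $Q$ and $q^2$ are integrable,
\begin{equation}\label{gaffney}
\int p^2\leq C_I\int(q^2+Q).
\end{equation}
By the Bochner formula and (\ref{kato}),
$$\Delta h_\lambda\geq\tfrac12\mu^2p^2-2q^2+2\mu\langle\nabla v,\nabla\Delta v\rangle+\mu R_{i\bar j}v_{\bar i}v_j .$$
Here $R_{i\bar j}$ is the sum of a bounded tensor and $-\tau^{-1}u_{i\bar j}$. We multiply by $\eta_k$, and integrate by parts once in the terms containing $\nabla\Delta v$ and $u_{i\bar j}$. Using $|\nabla u|\leq C$, $\mu Q\leq\lambda$ and $|\nabla\mu|\sqrt Q\leq\mu(p+q)$, we find
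$$\tfrac12\int\eta_k\mu^2p^2\leq\int h_\lambda\Delta\eta_k+C_I\int\eta_k\mu p\,(q+\sqrt Q)+C_I\int(q^2+Q)+o(1)$$
as $k\to\infty$. The first term on the right tends to $0$ by Lemma \ref{cut}(2). We absorb the second, and let $k\to\infty$ and then $\lambda\to\infty$. This proves (\ref{gaffney}).

Next, take an ample divisor $D\supset X_{\rm sing}$, so that $dd^c\rho_D=m\omega_X$. The sets $U_j=\{\rho_D<c_j\}$, for regular values $c_j\to\infty$, are strictly pseudoconvex and exhaust $X\setminus D$. A function $w$ vanishing on $\partial U_j$ can be written as $\kappa(\rho_D-c_j)$ near the boundary. By Stokes' theorem,
\begin{equation}\label{levi}
\int_{U_j}\big((\Delta w)^2-|dd^cw|^2\big)\omega^n=n(n-1)\int_{\partial U_j}\kappa^2\,d^c\rho_D\wedge dd^c\rho_D\wedge\omega^{n-2}\geq0 .
\end{equation}

For (1), solve $(\Delta-1)w_j=(\Delta-1)v$ on $U_j$ with zero boundary values. The $w_j$ are uniformly bounded, and converge to $v$ by Lemma \ref{mp}. The energy estimate, (\ref{levi}) and (\ref{gaffney}) give (1).

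For (2), we may assume $v(\cdot,a)=0$. Solve $\Box w_j=h_j$ with zero initial and boundary values, where $h_j$ is $\Box v$ cut off inside $U_j$. Again $w_j\to v$. We have
$$\frac{d}{dt}\int_{U_j}|\nabla w_j|^2\omega^n=-2\int_{U_j}\dot w_j\Delta w_j\,\omega^n-n(n-1)\int_{U_j}dw_j\wedge d^cw_j\wedge\ric\wedge\omega^{n-2}.$$
In the last term we substitute (\ref{basic}) and move one derivative off $dd^cu$. There is no boundary term, because $dw_j$ restricts to zero on $\partial U_j$. By (\ref{levi}), the right side is then at most $-\|\Delta w_j\|_2^2+C_I\|\nabla w_j\|_2^2+C$. Gronwall's lemma, (\ref{levi}) and (\ref{gaffney}) give (2). The backward equation is treated in the same way.

For (3), integrate $\int\eta_k^2|\nabla v|^2\langle\nabla v,\nabla v\rangle$ by parts and use Lemma \ref{hardy}.
\end{proof}

\section{Entropy and heat kernel bounds}\label{entropy}

\subsection{The gradient estimate}

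Let $\nabla_t\alpha=\partial_t\alpha+\ric(\alpha)$ on one-forms. Then $(\nabla_t-\Delta)dv=d\Box v$, and $\nabla_t-\Delta$ commutes with $J$. Hence $|\nabla v|$ and $|\dbar v|$ are subsolutions if $\Box v=0$.

\begin{lemma}\label{grad}
Let $s<t$ in $\cI$. If $h:M\to\mathbb{C}$ is smooth and bounded with $\nabla h\in L^2(dg_s)$, then
$$|\nabla P_{s,t}h|\leq P_{s,t}|\nabla h|,\qquad|\dbar P_{s,t}h|\leq P_{s,t}|\dbar h| .$$
\end{lemma}

\begin{proof}
Suppose first that $[s,t]$ is regular and $h\in C_c^\infty(M)$. The subsolution $v=(|\nabla P_{s,t}h|-\sup|\nabla h|)_+$ satisfies
$$\frac{d}{dt}\int\eta_k^2v^2\leq C\int|\nabla\eta_k|^2v^2+\Lambda\int\eta_k^2v^2 .$$
By Lemmas \ref{reg}(2) and \ref{hardy}, $v=0$. So the gradient is bounded, and Lemma \ref{mp} gives both inequalities.

They extend to $t=T$ and to $s=T$ by continuity. They extend to general $h$ by cutting off, since the kernel is bounded. For $s<T<t$, we use $P_{s,t}=P_{T,t}P_{s,T}$ for $h\in C_c^\infty(M)$ and cut off again.
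\end{proof}

From now on we fix $x_0\in M$ and $t_0\neq T$ with $|\tau_0|=|T-t_0|$ small. We write
$$\sigma=t_0-t,\qquad d\nu_t=d\nu_{x_0,t_0;t}=e^{-f}dg_t,\qquad S=\ric+\nabla^2f-\frac{g}{2\sigma}.$$
Unless stated otherwise, $\|\cdot\|_p$ is now the norm of $L^p(\nu_t)$. No constant $C$ will depend on $(x_0,t_0)$.

Lemma \ref{grad} implies hypercontractivity, as in \cite{HN} and \cite[Section 12]{BamH}:
\begin{equation}\label{hyper}
\|P_{s,t}h\|_{L^4(\nu_t)}\leq\|h\|_{L^2(\nu_s)}\qquad\text{if } t_0-s\geq3(t_0-t).
\end{equation}
Indeed, by density we may assume that $h$ and $1/h$ are positive and bounded, and that $\nabla h$ is bounded. Put $h_t=P_{s,t}h$. Applying (\ref{rep}) to $h_t\log h_t$, and using $|\nabla h_t|^2/h_t\leq P_{s,t}(|\nabla h|^2/h)$, we obtain
$$\textnormal{Ent}_{\nu_s}(h)\leq(t_0-s)\int h^{-1}|\nabla h|^2d\nu_s .$$
This holds at every time. By (\ref{rep}), it shows that $\|h_t\|_{L^{\gamma(t)}(\nu_t)}$ is non-increasing for $\gamma(t)=1+(t_0-s)/(t_0-t)$.

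\subsection{The entropy}

For a probability density $v$ at time $t$ and $\delta>0$, let
$$\cF(v)=\int\Big(\frac{|\nabla v|^2}{v}+Rv\Big)dg_t,\qquad\cW(v,\delta)=\delta\cF(v)-\int v\log v\,dg_t-n\log\delta .$$
We call $v$ \emph{admissible} if it is bounded, $\sqrt v\in W^{1,2}$ and $\cF(v)<\infty$.

\begin{proposition}\label{mono}
Let $a<b$ in $\cI$, let $v_b$ be admissible, and put $v_t=\int K(x,b;\cdot,t)v_b(x)\,dg_b(x)$. With $\delta_t=\delta+b-t$,
\begin{equation}\label{W}
\cW(v_a,\delta_a)+2\int_a^b\delta_t\int\Big|\ric-\nabla^2\log v_t-\frac{g}{2\delta_t}\Big|^2v_t\,dg_t\,dt\leq\cW(v_b,\delta).
\end{equation}
If $[a,b]$ is regular, then also $\cF(v_a)\leq n/(b-a)$.
\end{proposition}

\begin{proof}
Suppose first that $[a,b]$ is regular, and that $v_b$ is smooth, positive, and constant outside a compact set. Then $v$ and $1/v$ are bounded by Lemma \ref{mp}, and Lemma \ref{reg} applies to $v$. Let $\Pi=|\nabla v|^2/v+Rv$ and $N=\ric-\nabla^2\log v$. Perelman's identity $(-\partial_t-\Delta+R)(\Pi-2\Delta v)=-2|N|^2v$ gives
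$$\frac{d}{dt}\int\eta_k\Pi=2\int\eta_k|N|^2v+\int\big\langle\nabla\eta_k,\nabla\Pi-4\ric(\nabla v)-2v\nabla R\big\rangle .$$
The last integrand is bounded by a constant times
$$|\nabla\eta_k|\,(1+|\nabla v|)\,\big(1+|\nabla v|^2+|\nabla^2v|+|\ric|+|\nabla R|\big).$$
The last factor is square integrable in space-time, so this error tends to $0$ in $L^1$ by Lemma \ref{hardy}. Thus $\cF'=2\int|N|^2v\geq\cF^2/n$. Similarly $\frac{d}{dt}\int v\log v=\cF$. These two identities give both assertions.

Next we pass to limits. Suppose that uniformly bounded probability densities converge locally smoothly. Since $R\geq-\Lambda$, Fatou's lemma shows that $\cF$ and the left side of (\ref{W}) are lower semicontinuous. We use this three times.

For general admissible $v_b$ on a regular interval, approximate $v_b$ by normalizations of $h_i^2+1/i$, where $h_i\in C_c^\infty(M)$ are uniformly bounded and converge to $\sqrt{v_b}$ in $W^{1,2}$. For $a=T$, let $a$ decrease to $T$. For $b=T$, impose the normalization of $\zeta(\rho_Z/k)^2v_b$ as data at a time $b'<T$, and let $b'\to T$ and then $k\to\infty$. The right side of (\ref{W}) converges by Lemma \ref{hardy}.

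Finally, if $a<T<b$, then $v_T$ is admissible by (\ref{W}) on $[T,b]$, and we add the two inequalities.
\end{proof}

\begin{lemma}\label{lsi}
At time $t_0$, we have $\cW(v,\delta)\geq-C$ for all admissible $v$ and all $\delta\in(0,1]$. Moreover,
\begin{equation}\label{hk}
\int_{a_0}^{t_0}\sigma\|S\|_2^2\,dt\leq C,\qquad\int f\,d\nu_t\leq n\log\sigma+C,\qquad\int R\,d\nu_t\leq\frac{n}{t^*-t},
\end{equation}
where $t\ne T$, and $t^*=T$ if $t<T<t_0$, while $t^*=t_0$ otherwise.
\end{lemma}

\begin{proof}
We need a Sobolev inequality at time $a_0$, which we prove as in \cite{GPSS,GT}. For an open set $U\Subset X^\circ$ of volume $|U|$, let $G=c_U(1+|U|^{-1/2}1_U)$, where $c_U$ is chosen so that $\int G\omega^n=\int\omega^n$. On a resolution, the densities of $G\omega^n$ are uniformly bounded in $L^{1+\ep}$. By \cite{EGZ}, there is an $\omega$-plurisubharmonic solution of $(\omega+dd^c\psi)^n=G\omega^n$ with $-C\leq\psi\leq-1$.

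The arithmetic-geometric mean inequality gives $\Delta\psi\geq c|U|^{-1/2n}-n$ weakly on $U$. Testing against $-h^2/\psi$ for $h\in C^\infty_c(U)$, we get
$$\int(|\nabla h|^2+nh^2)\geq c|U|^{-1/2n}\int h^2 .$$
This Faber-Krahn inequality implies a Sobolev inequality \cite{BCLS}. Hence $\cW(\cdot,\delta)\geq-C$ at time $a_0$ for $\delta\in[c,C]$, and the first assertion follows from (\ref{W}).

Now let $v_{t_0}$ be the normalization of $\zeta(d_{t_0}^2(x_0,\cdot)/\delta)^2$. Since $x_0$ is a smooth point, $\cW(v_{t_0},\delta)\leq C(n)$ for small $\delta$. As $\delta\to0$, we have $v_t\to e^{-f}$. Proposition \ref{mono}, Fatou's lemma and $\cF\geq-\Lambda$ give (\ref{hk}).
\end{proof}

We now select the scales. Put
$$r_j^2=16^{-j}(t_0-a_0),\qquad s_j=t_0-r_j^2,\qquad I_j=[t_0-r_j^2/3,\ t_0-r_j^2/4].$$
Let $j_0$ be the largest $j$ with $r_j^2\geq16|\tau_0|$. For $j\leq j_0$, the interval $I_j$ lies before $T$, and on it both $\tau$ and $\sigma$ are comparable to $r_j^2$.

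\begin{lemma}\label{good}
There are $\ep_j\geq0$ with $\sum\ep_j^2\leq C$ and times $\bar t_j\in I_j$, for $j\leq j_0$, such that at time $\bar t_j$ we have $\ric\in L^2(dg)$ and
$$r_j^2\|S\|_2\leq C\ep_j,\qquad r_j^2\big(\|\ric\|_2+\|\nabla^2f\|_2+\|\nabla f\|_4^2\big)\leq C .$$
\end{lemma}

\begin{proof}
Let $\ep_j^2=\int_{I_j}\sigma\|S\|_2^2\,dt$. Applying (\ref{rep}) to $R$ and using (\ref{hk}), we get $\int_{I_j}\|\ric\|_2^2\,dt\leq Cr_j^{-2}$. Chebyshev's inequality gives a time at which $S$ and $\ric$, and hence $\nabla^2f$, satisfy the bounds.

The vector field $V=|\nabla f|^2(1+\ep|\nabla f|^2)^{-3/2}\nabla f$ is bounded, and $|\dv V|\leq C|\nabla^2f|\langle V,\nabla f\rangle^{1/2}$. Integrating by parts with $\eta_k$ gives $\int\langle V,\nabla f\rangle\,d\nu\leq C\|\nabla^2f\|_2^2$. Now let $\ep\to0$.
\end{proof}

\section{A normalization along the conjugate heat kernel}\label{norm}

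For a real one-form $\alpha$ at time $t$, we define
$$[\alpha]=\inf_{\psi\in C_c^\infty(M)}\|\alpha-d\psi\|_2,\qquad E(t)=[d^cu(\cdot,t)].$$
By Lemma \ref{hardy}, we may equally let $\psi$ range over bounded smooth functions with $\nabla\psi\in L^2(dg_t)$. Subtracting a pluriharmonic function from $u$ changes $d^cu$ locally by an exact form. So $E$ measures $\nabla u$ after the best normalization near the center of $\nu_t$. With closed forms in place of exact ones, this is the quantity of \cite{JS1}.

\begin{lemma}\label{evol}
Let $s=t_0-r^2\in\cI$, $\psi\in C_c^\infty(M)$ and $\alpha(t)=d^cu-dP_{s,t}\psi$. Then for $t\in[s,t_0)$,
$$\|\alpha(t)\|_2\leq\|\alpha(s)\|_2+Cr,\qquad E(t)\leq E(s)+Cr .$$
If $t_0-t\leq r^2/3$, then also $\|\alpha(t)\|_4\leq\|\alpha(s)\|_2+Cr$.
\end{lemma}

\begin{proof}
The form $\alpha$ is bounded by Proposition \ref{pot} and Lemma \ref{grad}. It satisfies $(\nabla_t-\Delta)\alpha=d^c\vartheta$, so that
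\begin{equation}\label{alpha}
\Box|\alpha|^2=-2|\nabla\alpha|^2+2\langle\alpha,d^c\vartheta\rangle .
\end{equation}
Hence $\Box(\sqrt{\ep+|\alpha|^2}+r\vartheta)\leq C/r$, and therefore $|\alpha(t)|\leq P_{s,t}|\alpha(s)|+Cr$. Now apply Jensen's inequality and (\ref{hyper}).
\end{proof}

The following inequality says that an almost closed form is almost exact at an almost self-similar time.

\begin{proposition}\label{hodge}
At any of the times $\bar t_j$, let $\alpha$ be a smooth real one-form on $X^\circ$ with $|\alpha|/(1+|\nabla f|)$ bounded and $d\alpha\in L^2(\nu)$. Then
$$[\alpha]^3\leq C(n)\big(\sqrt\sigma\,\|d\alpha\|_2+\sigma\|S\|_2\|\alpha\|_2\big)\|\alpha\|_4^2 .$$
\end{proposition}

\begin{proof}
We make two reductions. By Lemma \ref{good}, $|\nabla f|e^{-f/2}\in W^{1,2}$. So by Lemma \ref{hardy}, all terms converge if $\alpha$ is replaced by $\eta_k\alpha$, and we may assume that $\alpha$ has compact support.

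Next, let $f_\ep=-\log(e^{-f}+\ep)$ and $\gamma=e^{f_\ep-f}\leq1$. Then
$$\nabla f_\ep=\gamma\nabla f,\qquad\nabla^2f_\ep=\gamma\nabla^2f-\gamma(1-\gamma)\,df\otimes df .$$
By dominated convergence, the right side of the inequality for $f_\ep$ converges to that for $f$, while the left side is larger. So we may assume that $f$ is bounded, $\nabla f\in L^4(dg)$ and $\nu(X^\circ)\leq2$.

Fix $\ep>0$, and write $\dv_f=e^f\dv\,e^{-f}$. By exhaustion, there are solutions of
$$\Delta\psi_k-\eta_k\langle\nabla f,\nabla\psi_k\rangle-\ep\psi_k=\dv_f\alpha$$
which are bounded independently of $k$. Each $\Delta\psi_k$ is bounded. By Lemma \ref{reg}(1) and (3),
$$\|\nabla\psi_k\|_{W^{1,2}}\leq C'\big(1+\|\nabla f\|_4\|\nabla\psi_k\|_4\big)\leq C''\big(1+\|\nabla\psi_k\|^{1/2}_{W^{1,2}}\big),$$
with constants independent of $k$. A subsequence therefore converges to a bounded function $\psi$ with $\nabla\psi\in W^{1,2}$, such that $\xi=\alpha-d\psi$ satisfies $\dv_f\xi=-\ep\psi$. Since $\int\langle\xi,d\psi\rangle\,d\nu=\ep\|\psi\|_2^2\geq0$, we have
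\begin{equation}\label{proj}
[\alpha]^2\leq\|\xi\|_2^2\leq\int\langle\xi,\alpha\rangle\,d\nu,\qquad\|\xi\|_2\leq\|\alpha\|_2 .
\end{equation}

Let $*$ denote adjoints with respect to $\nu$. The weighted Weitzenb\"ock formula reads
$$\nabla^*\nabla\xi+\frac{\xi}{2\sigma}+S(\xi)=d^*d\alpha+\ep\,d\psi .$$
For $\lambda>0$, put $\hat\xi=\xi/\sqrt{\lambda^2+|\xi|^2}$. The Hessian of $\xi\mapsto\sqrt{\lambda^2+|\xi|^2}$ lies between $0$ and $1/\lambda$. Hence $\langle\nabla\xi,\nabla\hat\xi\rangle\geq\lambda|\nabla\hat\xi|^2$. Also $|\hat\xi|\leq1$ and $\langle\xi,\hat\xi\rangle\geq|\xi|-\lambda$. Testing against $\eta_k\hat\xi$ and letting $k\to\infty$, we obtain
$$\lambda\|\nabla\hat\xi\|_2^2+\frac{\|\xi\|_1-2\lambda}{2\sigma}\leq\|S\|_2\|\xi\|_2+C\|d\alpha\|_2\|\nabla\hat\xi\|_2+C\ep\|\alpha\|_2 .$$
We absorb the gradient term and let $\lambda$ decrease to $\sqrt\sigma\|d\alpha\|_2$. This gives
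$$\|\xi\|_1\leq C\big(\sqrt\sigma\|d\alpha\|_2+\sigma\|S\|_2\|\alpha\|_2+\ep\sigma\|\alpha\|_2\big).$$
By (\ref{proj}) and H\"older's inequality, $\|\xi\|_2^2\leq\|\xi\|_1^{1/2}\|\xi\|_2^{1/2}\|\alpha\|_4$. Thus $[\alpha]^3\leq\|\xi\|_1\|\alpha\|_4^2$, and we let $\ep\to0$.
\end{proof}

\section{Upper bound of the Ricci potential}\label{upper}

\begin{proposition}\label{Ebound}
For all $j\leq j_0$, we have $E(s_j)\leq Cr_j$.
\end{proposition}

\begin{proof}
Let $A_j=1+E(s_j)/r_j$. Then $A_0\leq C$ by Proposition \ref{pot}. For $j\leq j_0$, take $\alpha$ as in Lemma \ref{evol} with $s=s_j$ and $\|\alpha(s_j)\|_2\leq A_jr_j$. At time $\bar t_j$ we have
\begin{equation}\label{L4}
\|\alpha\|_4\leq CA_jr_j,\qquad\|d\alpha\|_2=\|\omega-\theta-\tau\ric\|_2\leq C .
\end{equation}
Proposition \ref{hodge} gives $E(\bar t_j)^3\leq Cr_j^3(1+\ep_jA_j)A_j^2$. Since $E(s_{j+1})\leq E(\bar t_j)+Cr_j$, we conclude that
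$$A_{j+1}\leq\big(\tfrac14+C\ep_j^{1/3}\big)A_j+C .$$
As $\sum\ep_j^2\leq C$, the coefficient exceeds $\frac12$ for at most $C$ indices, and it is always at most $C$. So $A_j\leq C$.
\end{proof}

\begin{proof}[Proof of part (1) of Theorems \ref{main1} and \ref{main2}]
Let $r^2=|\tau_0|/2$ and $s=t_0-r^2$. The interval $[s,t_0]$ is regular, and $|\tau|\leq3r^2$ on it. Since $r_{j_0}\leq Cr$, Proposition \ref{Ebound} and Lemma \ref{evol} give $E(s)\leq Cr$. So there is a form $\alpha$ as in Lemma \ref{evol} with $\|\alpha(t)\|_2\leq Cr$ for all $t\in[s,t_0)$.

We have $|\beta|^2=|\theta+d\alpha|^2\leq C(1+|\nabla\alpha|^2)$. By (\ref{basic}), (\ref{alpha}) and Proposition \ref{pot}, for a large fixed $A$ the function
$$W=\tau^2R+A|\alpha|^2+r^2\vartheta$$
is bounded and satisfies $\Box W\leq C+Cr^{-2}|\alpha|^2$. By (\ref{hk}), $\int R\,d\nu_s\leq n/r^2$. Hence (\ref{rep}) gives
$$\tau_0^2R(x_0,t_0)\leq W(x_0,t_0)\leq\int W\,d\nu_s+Cr^2\leq C|\tau_0| .$$
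Since $M$ is dense and $R\geq-\Lambda$, this proves (1).
\end{proof}

Together with Proposition \ref{pot} and (\ref{basic}), this shows that
\begin{equation}\label{ulip}
|\partial_tu|+|\Delta u|\leq C\qquad\text{on }M\times\cI .
\end{equation}

\section{The diameter of the fibres}\label{diameter}

\subsection{Counting disjoint balls}

The following is the counting argument of \cite{JST1}, with a weighted volume in place of the total volume.

\begin{proposition}\label{count}
For any $B>0$, there exists $C>0$ with the following property. Suppose $v\geq0$ is smooth and bounded on $M$, and at time $t_0$,
$$\Delta v\geq-\frac{B}{|\tau_0|}v,\qquad\int v\,dg_{t_0}\leq B|\tau_0|^n .$$
Then every connected subset of $\{v\geq1\}$ has diameter at most $C|\tau_0|^{1/2}$.
\end{proposition}

\begin{proof}
Put $r=|\tau_0|^{1/2}$. For $h\in C_c^\infty(M)$ with $\int h^2=1$, apply Lemma \ref{lsi} with $\delta^{-1}=\int|\nabla h|^2+r^{-2}$. Since $R\leq Cr^{-2}$, we get
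$$\int h^2\log h^2\leq n\log\Big(\int|\nabla h|^2+r^{-2}\Big)+C .$$
By \cite{BCLS}, this implies the Sobolev inequality
$$\Big(\int|h|^{\frac{2n}{n-1}}\Big)^{\frac{n-1}{n}}\leq C\int(|\nabla h|^2+r^{-2}h^2).$$
Since $v$ is bounded, Lemma \ref{hardy} allows us to run Moser's iteration on balls. It gives $v(x)\leq Cr^{-2n}\int_{B(x,r)}v$. So there are at most $C$ disjoint balls of radius $r$ centered in $\{v\geq1\}$. This set is therefore covered by at most $C$ balls of radius $2r$, and the assertion follows.
\end{proof}

\subsection{Peak sections}

We now construct $v$, using H\"ormander's method as in \cite{DS,JST2}. Sections of $\mathcal{O}(k)$ carry the Fubini-Study norm.

\begin{proposition}\label{peak}
If $|\tau_0|$ is small enough, then for every $x_0\in M$ there exist $k,\kappa\in(0,C/|\tau_0|]$ and $F\in H^0(Y,\mathcal{O}(k))$ such that $v=|F|^2e^{-\kappa u(\cdot,t_0)}$ satisfies
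$$v(x_0)=1,\qquad\int v\,dg_{t_0}\leq C|\tau_0|^n .$$
\end{proposition}

\begin{proof}
\emph{Step 1: the scale.} Let $B$ be a large constant, to be fixed below. Since $\sum\ep_j^2\leq C$, for small $|\tau_0|$ there is $j\leq j_0$ with
$$\ep_j\leq B^{-1},\qquad B|\tau_0|\leq r_j^2\leq C(B)|\tau_0| .$$
Put $r=r_j$, $s=\bar t_j$ and $\kappa=(T-s)^{-1}$. Choose $k\in\mathbb{N}$ with $0\leq k\ell-\kappa<\ell$.

Take unitary homogeneous coordinates with $\Phi(x_0)=[1:0:\dots:0]$. Let $\varsigma$ be the first one, and let $z$ be the affine coordinates. Put
$$\phi=\log(1+|z|^2),\qquad\tilde\phi=\zeta(|z|^2)\phi,\qquad\mathsf d=\frac{|z|^2}{1+|z|^2}.$$
Since $\vartheta\leq C$, we have $|\Delta\mathsf d|\leq C$ and $|\nabla\mathsf d|^2+|\nabla\tilde\phi|^2+|dd^c\tilde\phi-\ell\theta|\leq C\mathsf d$. Applying (\ref{rep}) to $\mathsf d$ and then to $\mathsf d^2$ gives
\begin{equation}\label{moment}
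\|\mathsf d\|_{L^2(\nu_t)}\leq Cr^2,\qquad t\in[s,t_0).
\end{equation}

\emph{Step 2: an almost holomorphic section.} Let $\alpha$ be the form in (\ref{L4}), and at time $s$ put $\alpha'=\kappa\alpha+d^c(k\tilde\phi-f)$. Then $\|\alpha'\|_4\leq C/r$, and
$$d\alpha'=\Big(\frac\omega\sigma-\ric-dd^cf\Big)+\Big(\kappa-\frac1\sigma\Big)\omega+(k\ell-\kappa)\theta+k(dd^c\tilde\phi-\ell\theta).$$
The first bracket is bounded by $C|S|$. Hence $r^2\|d\alpha'\|_2\leq C(B^{-1}+r^2)$, and Proposition \ref{hodge} gives $(r[\alpha'])^3\leq C(B^{-1}+r^2)$.

Let $\delta>0$ be small. We fix $B$ large, and then take $|\tau_0|$ small. We obtain a real function $\psi$, bounded and with bounded gradient, such that
$$r^2\big\|\dbar(\kappa u+k\tilde\phi-f+\sqrt{-1}\psi)\big\|_2^2<\delta .$$
Put $K_\ep=e^{-f}+\ep$ and
$$2w_s=\kappa u+k\tilde\phi+\log K_\ep+\sqrt{-1}\psi .$$
The function $w_s$ is bounded. By dominated convergence, for small $\ep>0$ we have $\int K_\ep\,dg_s\leq2$ and
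\begin{equation}\label{small}
r^2\int|\dbar w_s|^2K_\ep\,dg_s<\delta .
\end{equation}
Let $w=P_{s,t}w_s$ and $\Sigma=\varsigma^ke^w$. At time $s$ we have $|\Sigma|^2e^{-\kappa u}\leq K_\ep$, and by (\ref{basic}),
$$k\ell\theta+\kappa\,dd^cu+\ric\geq\kappa\omega .$$
Apply H\"ormander's estimate \cite{Dem} on a Stein Zariski open subset of $X^\circ$. It gives a holomorphic section $F$ with
\begin{equation}\label{horm}
\int|F-\Sigma|^2e^{-\kappa u}dg_s\leq C\delta,\qquad\int|F|^2e^{-\kappa u}dg_s\leq C .
\end{equation}
The section $F$ extends to $X^\circ$ because it is square integrable, and to $X$ by normality. It descends to $Y$.

\emph{Step 3: the value at $x_0$.} On $\{\varsigma\neq0\}$, the function $G=F/\Sigma$ satisfies $G_{\bar i}=-Gw_{\bar i}$ and $\Box G=G_iw_{\bar i}$. Let $\gamma=G-1$ and $\Gamma=\log(1+|\gamma|^2)$. A direct computation gives
$$\Box\Gamma=\frac{2\,\textnormal{Re}\big(\bar\gamma(1-\bar\gamma)G_iw_{\bar i}\big)-|\partial G|^2-|\dbar G|^2}{(1+|\gamma|^2)^2}\leq2|\dbar w|^2 .$$
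The function
$$\tilde\Gamma=\Gamma-k(\phi-\tilde\phi)=\log\big(|\Sigma|^2+|F-\Sigma|^2\big)-2\,\textnormal{Re}\,w+k\tilde\phi$$
is bounded from above. By Lemma \ref{grad}, it satisfies
$$\Box\tilde\Gamma\leq2P_{s,t}|\dbar w_s|^2+Ck\,\mathsf d,\qquad\tilde\Gamma(\cdot,s)\leq|F-\Sigma|^2e^{-\kappa u}/K_\ep .$$
Lemma \ref{mp} remains valid on $M\cap\{\varsigma\neq0\}$, since we can add $\phi+Ct$ to the barrier. By (\ref{moment}), (\ref{small}) and (\ref{horm}), it gives
$$\Gamma(x_0,t_0)\leq C(\delta+r^2).$$
The constant does not depend on $B$. So we can fix $\delta$ such that $|G(x_0,t_0)|\geq\frac12$.

By (\ref{rep}) and (\ref{hk}),
$$2\,\textnormal{Re}\,w(x_0,t_0)\geq\int(\kappa u-f)\,d\nu_s\geq\kappa u(x_0,t_0)-n\log r^2-C .$$
Therefore $|F|^2e^{-\kappa u}\geq cr^{-2n}$ at $(x_0,t_0)$. On the other hand, (\ref{ulip}) gives $\kappa|u(\cdot,t_0)-u(\cdot,s)|\leq C$, and $R\geq-\Lambda$ gives $dg_{t_0}\leq C\,dg_s$. So the second bound in (\ref{horm}) also holds at time $t_0$. It remains to rescale $F$.
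\end{proof}

\begin{proof}[Proof of part (2) of Theorems \ref{main1} and \ref{main2}]
Fix $t_0$ and $y\in Y$, and write $\Phi$ for the morphism to $Y$ at time $t_0$. Choose $x_i\in M$ with $\Phi(x_i)\to y$ and
$$u(x_i,t_0)\to\limsup_{x\in M,\ \Phi(x)\to y}u(x,t_0).$$
Let $F_i$ and $v_i$ be given by Proposition \ref{peak} at $x_i$. As $t_0$ is fixed, the $F_i$ lie in a bounded subset of a finite dimensional space, and $|F_i|(\Phi(x_i))$ is bounded away from $0$. In particular, the functions $|F_i|^2$ are equicontinuous on $Y$. Hence there are an index $i$ and a connected neighborhood $V$ of $y$ such that on $U=\Phi^{-1}(V)\cap M$,
$$|F_i|^2\geq\tfrac12|F_i|^2(\Phi(x_i)),\qquad u(\cdot,t_0)\leq u(x_i,t_0)+|\tau_0| .$$
Thus $v_i\geq c$ on $U$, with $c$ independent of $t_0$ and $y$. By (\ref{ulip}),
$$\Delta v_i\geq-(k\ell\vartheta+\kappa\Delta u)v_i\geq-C|\tau_0|^{-1}v_i .$$
The set $U$ is connected, because $\Phi$ is proper with connected fibres and $X$ is normal. It is dense in $\Phi^{-1}(V)\cap X^\circ$. Proposition \ref{count}, applied to $v_i/c$, completes the proof.
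\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
After each surgery, the flow is again a solution of the type considered in the introduction \cite{ST}. So Theorem \ref{main1} applies at every $T_i$, and Theorem \ref{main2} applies for $i<N$. On the remaining compact time intervals, $R$ is bounded by Proposition \ref{pot} and by the smoothness of the initial metric.
\end{proof}

\end{document}
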